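\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
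\newcommand{\fp}{\mathfrak{p}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Derived categories of Schur algebras and divided powers of parabolic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the derived category of every block of every classical or quantized
Schur algebra $S(n,d)$ by an explicit graded algebra, with no restriction on $n$,
$d$ or the characteristic. As an application we determine the cohomology ring of
the first Frobenius kernel of $GL(n)$ in every characteristic.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$, let
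$q\in k^{\times}$, and let $S_q(n,d)$ be the $q$-Schur algebra. For $q=1$ this is
the Schur algebra $S(n,d)$. Let $e$ be the least positive integer with
$1+q+\cdots+q^{e-1}=0$. We assume that $e$ exists, since otherwise $S_q(n,d)$ is
semisimple. Bekkert and Futorny \cite{BF} showed that the bounded derived category
$\bD^b(S(n,d))$ is wild outside a short list of cases. In general, then, its
objects cannot be listed, and one looks for an explicit model of the whole category.

Such models have been studied at two extremes. For $n\geq d$, blocks of the same
weight are derived equivalent \cite{CR}. When $q=1$ and the weight is less than
$p$ they are described by wreath products \cite{CT}. For arbitrary weight, models
were conjectured in \cite{Tu} and \cite{KM2}, and the analogous conjecture for
Hecke algebras was proved in \cite{EK}. For $n<e$, blocks are described by
equivariant sheaves on cotangent bundles of flag varieties. This was proved in
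\cite{ABG} for regular blocks of quantum groups in characteristic zero, and in
\cite{AR} for $q=1$ and $p>n$. The range $e\leq n<d$ is covered by neither theory.
We give one model for all $n$ and $d$.

Let $\rho$ be an $e$-core with at most $n$ parts and let $d=|\rho|+ew$. Denote by
$B(n,\rho,w)$ the direct factor of $S_q(n,d)$ that corresponds to the partitions
with core $\rho$. For $0\leq i<e$ put
$$n_i=\#\{\,1\leq j\leq n \mid \rho_j+n-j\equiv i \pmod e\,\}.$$
Let $\fp$ be the associative algebra of block upper triangular $n\times n$ matrices
with diagonal blocks of sizes $n_0,\dots,n_{e-1}$, taken in any order. Let $\fn$ be
the ideal of matrices with zero diagonal blocks. Form the graded algebra
$\fe=\fp\oplus\fn[1]$, in which $\fp$ has degree $0$ and the bimodule $\fn$ has
degree $-1$ and square zero. Its $w$-th divided power is the graded algebra
$$\Gamma^w(\fe)=k\otimes_{\Z}\bigl(\fe_{\Z}^{\otimes w}\bigr)^{S_w}
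=\bigoplus_j\Gamma^{w-j}(\fp)\otimes\Lambda^j(\fn)[j],$$
where the usual sign rule is applied. We regard it as a dg algebra with zero
differential, and write $\per$ for the derived category of perfect dg modules.
The Frobenius twist of $M$ is denoted by $M^{(1)}$. Our main result is as follows.

\begin{theorem}\label{main}
Let $n$, $\rho$, $w$ and $p$ be arbitrary.
\begin{itemize}
\item[(i)] There is an equivalence of triangulated categories
$$\bD^b(B(n,\rho,w))\simeq\per\Gamma^w(\fe).$$
\item[(ii)] If $q=1$, the equivalence can be chosen to take $L(\rho)\otimes M^{(1)}$
to $M$ for every Weyl module and every dual Weyl module $M$ of $S(n,w)$. Here
$\Gamma^w(\fe)$ acts on $M$ through its quotient $\Gamma^w(\fp)\subset S(n,w)$.
\end{itemize}
\end{theorem}

If at least two of the $n_i$ are non-zero, then $B(n,\rho,w)$ is a block
\cite{D2}, \cite{Co}. Otherwise $\Gamma^w(\fe)=S(n,w)$, which is semisimple or is
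covered by the theorem in a smaller degree. So all blocks are described. For $w=1$
one gets the derived categories of the algebras $A_m$ of \cite{BF}, where $m$ is the
number of non-zero $n_i$.

\begin{corollary}\label{cor}
The category $\bD^b(B(n,\rho,w))$ depends only on $k$, $w$ and the multiset of
non-zero numbers among $\min(n_0,w),\dots,\min(n_{e-1},w)$.
\end{corollary}

Let $G=GL(n)$ and let $P$ be the group of units of $\fp$. A
$\Gamma^w(\fe)$-module is a $P$-equivariant module over $\Lambda(\fn)$, and such
modules are Koszul dual to equivariant sheaves on $T^*(G/P)$. In this sense
Theorem~\ref{main} is a form of the theorems of \cite{ABG} and \cite{AR} for
polynomial representations, valid in all characteristics. It concerns one degree
at a time: we do not claim that the equivalences for different $w$ are compatible.

Now let $p>0$ and let $G_1$ be the first Frobenius kernel of $G$. For $p>n$ the
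cohomology of $G_1$ is the coordinate ring of the nilpotent cone \cite{AJ},
\cite{FP1}. For smaller $p$ some cases were computed in \cite{AJ}, and the ring is
known up to nilpotents and $p$-th powers \cite{SFB}. The analogous problem for
quantum groups in characteristic zero was treated in \cite{BNPP}, and related
Ext groups for large $n$ were computed in \cite{To}. To our knowledge the ring
itself has not been determined in general.

\begin{theorem}\label{frob}
Let $G=GL(n)$, with $n$ and $p>0$ arbitrary.
\begin{itemize}
\item[(i)] The cohomology $H^{\bullet}(G_1,k)$ vanishes in odd degrees, and there is
a $G$-equivariant isomorphism of graded algebras
$$H^{2\bullet}(G_1,k)\cong k[\mathcal N_p]^{(1)},$$
where $\mathcal N_p$ is the reduced variety of $n\times n$ matrices $x$ with $x^p=0$.
\item[(ii)] More generally, let $\rho$ be a $p$-core with at most $n$ parts. Then
$\Ext^{\bullet}_{G_1}(L(\rho),L(\rho))$ vanishes in odd degrees, and
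$\Ext^{2\bullet}_{G_1}(L(\rho),L(\rho))\cong k[G\cdot\fn]^{(1)}$ as graded
$G$-algebras.
\end{itemize}
\end{theorem}

The paper is organized as follows. Section 2 fixes notation and states the results
that we quote, chiefly two theorems of Losev and of Evseev and Kleshchev. In
Section 3 we prove Theorem~\ref{main}. We embed $\bD^b(B(n,\rho,w))$ in the derived
category of a block with $n\geq d$, move this subcategory into a Rouquier block by
Rickard complexes, and there compute the dg endomorphism algebra of a generator.
In Section 4 we prove Theorem~\ref{frob}.

\section{Preliminaries}

We put $\ell=e-1$ and $I=\Z/e\Z=\{0,\dots,\ell\}$. The number of parts of a
partition $\la$ is $l(\la)$, and $\langle\,\cdot\,\rangle$ denotes the thick
subcategory generated by a set of objects. The case $w=0$ is trivial, so we assume
$w\geq1$.

\subsection{Schur algebras.}

We refer to \cite{D3} and \cite{Mat} for the following facts. Let $H_d$ be the Hecke
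algebra of $S_d$, with generators $T_r$ satisfying $(T_r-q)(T_r+1)=0$. For a
composition $\alpha$ of $d$, let $M^{\alpha}$ be the module induced from the
character $T_r\mapsto q$ of the corresponding parabolic subalgebra. Then $S_q(n,d)$
is the endomorphism algebra of the sum of the $M^{\alpha}$ over the compositions
with $n$ non-negative parts. It has an anti-involution fixing the projections onto
the $M^\alpha$. It is quasi-hereditary, with standard (Weyl), costandard and simple
modules $\Delta(\la)$, $\nabla(\la)$, $L(\la)$, where $l(\la)\leq n$.

For $N\geq d$ the category $\cP_d$ of $S_q(N,d)$-modules does not depend on $N$.
The projective module $P^{\alpha}$ attached to $M^{\alpha}$ has a filtration in
which $\Delta(\la)$ occurs $K_{\la\alpha}$ times, where $K_{\la\alpha}$ is the Kostka
number. The blocks $\cP(\rho,w)$ of $\cP_d$, and the blocks of $H_d$, are labelled
by cores and weights. A block of $H_d$ of weight $w$ has as many simple modules as
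there are $\ell$-tuples of partitions of total size $w$.

The algebra $S_q(n,d)$ is an idempotent truncation of $S_q(N,d)$ for large $N$ and
has finite global dimension. So the derived left adjoint of the truncation functor
gives an equivalence
\begin{equation}\label{embed}
\bD^b(B(n,\rho,w))\simeq\langle\Delta(\la)\mid l(\la)\leq n\rangle
\subset\bD^b(\cP(\rho,w)).
\end{equation}

We display every partition $\la$ on an abacus with beads at the positions
$\la_j+n-j$, $j\geq1$. The position $i+er$ lies on runner $i\in I$ in row $r$.
Adding a node moves a bead from some position $x-1$ to $x$. We call $x$ the
{\em position} of the node and $x\bmod e$ its {\em letter}.

A core is determined by the first vacant positions of its runners. An
{\em ordered core} is a list $a=(a_0,\dots,a_\ell)$ of these positions in some
order. Thus ordered cores are the tuples of integers with distinct residues modulo
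$e$ and with sum $en+\binom e2$. If $\la$ has core $a$, we write $\la^i$ for the
partition displayed on the runner that contains $a_i$. The weight of $\la$ is
$\sum|\la^i|$.

For $j\in I$, let $s_j$ be the permutation of $\Z$ that interchanges $x-1$ and $x$
for all $x\equiv j\pmod e$. The $s_j$ generate the affine symmetric group. It acts
on partitions, and it acts transitively on ordered cores. We call $a$ a
{\em Rouquier core} if $a_i=i+er_i$ with $r_{i+1}-r_i\geq w$ for all $i<\ell$.

\subsection{Rickard complexes.}

For $j\in I$, the functors $E_j$ and $F_j$ of $j$-restriction and $j$-induction form
an $\mathfrak{sl}_2$-categorification on $\bigoplus_d\cP_d$; see \cite[\S7]{CR},
\cite{HY}, \cite{W}. The module $F_j\Delta(\la)$ (resp., $E_j\Delta(\la)$) has a
filtration with one factor $\Delta(\mu)$ for each $\mu$ obtained from $\la$ by
adding (resp., removing) a node with letter $j$.

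For any $\mathfrak{sl}_2$-categorification, the Rickard complex and its adjoint
induce mutually inverse self-equivalences of the bounded derived category, which
exchange opposite weight spaces \cite[Theorem 6.4]{CR}. Their terms are products of
divided powers, $E^{(a)}F^{(b)}$ or $F^{(b)}E^{(a)}$. By the next theorem they
realize Ringel duality. We denote by $\Theta$ the one that takes standard objects
to costandard objects, and by $\Theta^{-1}$ the other.

Order $\{0,1\}^m$ by putting $t\leq u$ if $\sum_{r\geq s}t_r\leq\sum_{r\geq s}u_r$
for all $s$, with equality for $s=1$. Let $\bar t$ be obtained from $t$ by
interchanging $0$ and $1$.

\begin{cited}[Losev {\cite[\S7]{L}}]\label{losev}
Consider a highest weight category with poset $\{0,1\}^m$ that carries an
$\mathfrak{sl}_2$-categorification. Suppose that $F\Delta(t)$ (resp., $E\Delta(t)$)
has a filtration with one factor $\Delta(u)$ for each $u$ obtained from $t$ by
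changing one $0$ to $1$ (resp., one $1$ to $0$). Then $\Theta\Delta(t)$ is
isomorphic to a shift of $\nabla(\bar t)$ for every $t$.
\end{cited}

\subsection{Zigzag Schur algebras.}

The zigzag algebra $Z$ has a $\Z$-basis consisting of orthogonal idempotents
$\epsilon_i$ and cycles $c_i$ for $0\leq i\leq\ell$, and arrows
$a_{ij}=\epsilon_ia_{ij}\epsilon_j$ for $|i-j|=1$. We have $a_{ij}a_{ji}=c_i$, and
all other products of arrows and cycles are zero. It is a superalgebra in which the
arrows are odd. The quotient $A=Z/(c_\ell)$ is the algebra $A_e$ of \cite{BF}.

Fix $N\geq\max(n,w)$. Write $M_N(Z)=\fa\oplus\fc\oplus\mathfrak o$, where the
summands are spanned by the $\epsilon_iE_{st}$, the $c_iE_{st}$ and the
$a_{ij}E_{st}$. The sum over $w$ of the invariants $(M_N(Z)^{\otimes w})^{S_w}$ is
an algebra under the shuffle product $*$, with divided powers
$x^{(m)}=x^{\otimes m}$ for even $x$. Consider the lattice spanned by the shuffle
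products, of total degree $w$, of divided powers of the $\epsilon_iE_{st}$, ordinary
powers of the $c_iE_{st}$, and distinct elements $a_{ij}E_{st}$. It is the part of
degree $w$ of
\begin{equation}\label{gsl}
\Gamma(\fa)\otimes S(\fc)\otimes\Lambda(\mathfrak o),
\end{equation}
and it is a subring of $M_N(Z)^{\otimes w}$ by \cite[Theorem 1]{KM1}. Tensoring with
$k$ gives an algebra $\cT'$. The same construction for $A$ gives an algebra $\cT$.
It is the quotient of $\cT'$ by the span of the monomials that involve $c_\ell$.

Let $\mu=(\mu^i_s)$, $0\leq i\leq\ell$, $1\leq s\leq N$, be a family of non-negative
integers with sum $w$. We call $i$ the {\em colour}, and
$(|\mu^0|,\dots,|\mu^\ell|)$ the {\em type} of $\mu$. Let $\xi_\mu$ be the shuffle
product of the $(\epsilon_iE_{ss})^{(\mu^i_s)}$. The $\xi_\mu$ are orthogonal
idempotents with sum $1$.

Both $\cT'$ and $\cT$ are graded by path length, with degree zero part
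$\bigoplus S(N,w_0)\otimes\cdots\otimes S(N,w_\ell)$, the sum being over all types.
Hence each simple module, and so each indecomposable projective module, has a type.
The projective modules generated by those $\xi_\mu$ of a given type for which all
$\mu^i$ are partitions form a basis of the corresponding part of the Grothendieck
group $K_0$ of projective modules.

\subsection{KLR algebras.}

We use the KLR algebra $R$ of the cyclic quiver with $e+1$ vertices $0,\dots,e$
\cite{KL}, \cite{R}. Two letters are {\em adjacent} if they differ by $\pm1$ modulo
$e+1$. Let $\Pol=\bigoplus_{\bj}k[y_1,\dots,y_m]1_{\bj}$, where $\bj=j_1\cdots j_m$
runs over all words in $0,\dots,e$. Then $R$ is the algebra of operators on $\Pol$
generated by the projections $1_{\bj}$, the operators $y_r1_{\bj}$, and the
operators $\psi_r1_{\bj}$ given by
$$\psi_r(g1_{\bj})=\begin{cases}
(y_r-y_{r+1})^{-1}(g-\tau_rg)\,1_{\bj}&\text{if } j_r=j_{r+1},\\
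(y_r-y_{r+1})(\tau_rg)\,1_{\tau_r\bj}&\text{if $j_r>j_{r+1}$ are adjacent},\\
(\tau_rg)\,1_{\tau_r\bj}&\text{otherwise}.
\end{cases}$$
Here $\tau_r$ is the transposition $(r,r+1)$. The {\em basis theorem} says that the
elements $y^a\psi_\pi1_{\bj}$ form a basis of $R$, for any choice of a reduced
expression of the permutation $\pi$ for each pair $(\pi,\bj)$. Concatenation of
diagrams is denoted by $\otimes$. A divided word
$\bj=j_1^{(m_1)}\cdots j_r^{(m_r)}$ also defines an idempotent $1_{\bj}$. The module
$R1_{\bj}$ is induced from the polynomial representation of a product of nil-Hecke
algebras.

Consider partitions displayed on an abacus with $e+1$ runners and a fixed charge.
They form an orthonormal basis of the Fock space. Let $f_j$ be the operator that
adds a node with letter $j$ in all possible ways, and put
$f_{\bj}=f_{j_r}^{(m_r)}\cdots f_{j_1}^{(m_1)}$. Let $\Lambda$ be the fundamental
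weight given by the letter of the first node, and let $R^{\Lambda}$ be the
cyclotomic quotient of $R$. Its blocks are finite-dimensional graded algebras
labelled by $(e+1)$-cores and weights. By the categorification theorem \cite{KK},
there is an additive map $\ch$ from finite-dimensional projective
$R^{\Lambda}$-modules to the Fock space such that
\begin{equation}\label{dim}
\ch R^{\Lambda}1_{\bj}=f_{\bj}\varnothing,\qquad \dim\Hom(Q,Q')=(\ch Q,\ch Q').
\end{equation}

Take a Rouquier core for $e+1$ runners. Identify the partition that has this core
and quotient $(\nu^0,\dots,\nu^e)$ with the product of Schur functions
$\prod\mathsf s_{\nu^i}(X_i)$ in $e+1$ sets of variables. Let $\mathsf h_m$ and
$\mathsf e_m$ be the complete and elementary symmetric functions.

\begin{cited}[Evseev--Kleshchev {\cite{EK}}]\label{ek}
The block of $R^{\Lambda}$ with this core and weight $w$ is Morita equivalent to
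$\cT'$, in such a way that
\begin{equation}\label{gg}
\ch\cT'\xi_\mu=\prod_{i,s}\ \sum_{b+c=\mu^i_s}\mathsf h_b(X_i)\,\mathsf e_c(X_{i+1}).
\end{equation}
\end{cited}

The equivalence is Theorem A of \cite{EK}, which holds over $\Z$. The Turner double
that appears there is identified with $\cT'$ in \cite{KM1}. By its construction,
the equivalence matches $\xi_\mu$ with a Gelfand--Graev idempotent. An entry
$m=\mu^i_s$ contributes to this idempotent the divided word
$0^{(m)}e^{(m)}\cdots(i+2)^{(m)}1^{(m)}\cdots(i+1)^{(m)}$, up to the order of
non-adjacent letters. Formula (\ref{gg}) is the count of tableaux for these words
made in \cite{EK}; see also \cite{CT} and \cite{LM}.

\section{Derived categories of blocks}

For an ordered core $a$ and non-negative integers $\bn=(n_0,\dots,n_\ell)$, let
$\Pi(a,\bn)$ be the set of partitions $\la$ with core $a$ and weight $w$ such that
$l(\la^i)\leq n_i$ for all $i$. Put
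$$\cC(a,\bn)=\langle\Delta(\la)\mid\la\in\Pi(a,\bn)\rangle\subset\bD^b(\cP(a,w)).$$
In general $\Pi(a,\bn)$ is neither an ideal nor a coideal in the dominance order.

\subsection{Changing the core.}

\begin{proposition}\label{reflect}
For every $j\in I$, one of the functors $\Theta_j^{\pm1}$ attached to $E_j,F_j$ maps
$\cC(a,\bn)$ onto $\cC(s_ja,\bn)$.
\end{proposition}

\begin{proof}
Say that two partitions are in the same {\em family} if they have the same nodes
with letters other than $j$. Given a family $\cF$, let $x_1<\cdots<x_m$ be the
positions $x\equiv j$ for which exactly one of $x-1$ and $x$ carries a bead. Put
$t_r=1$ if the bead is at $x_r$, and $t_r=0$ otherwise. This identifies $\cF$, with
its dominance order, with the poset $\{0,1\}^m$. The reflection $s_j$ acts on it by
$t\mapsto\bar t$.

We first attach to $\cF$ a category as in Theorem~\ref{losev}. Let $N_x(\la)$ be the
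number of nodes of $\la$ with position in $\{x,x+e,x+2e,\dots\}$. We claim that
$[\Delta(\mu):L(\la)]\neq0$ implies $N_x(\la)\leq N_x(\mu)$ for all $x$. By the
Jantzen sum formula \cite{JM}, $\la$ is reached from $\mu$ by a sequence of moves of
a rim hook to a lower place, each of which preserves the block. Such a move replaces
an interval of positions by an interval further to the left with the same multiset
of residues. This does not increase any $N_x$, and the claim follows.

A family is determined by the numbers $N_x$ with $x\not\equiv j$, so these numbers
define a partial order on families. By the claim, the partitions in the families
$\leq\cF$ label a highest weight Serre subcategory, and so do those in the families
$<\cF$. Both subcategories are stable under $E_j$ and $F_j$. Their quotient
$\cP_{\cF}$ satisfies the hypotheses of Theorem~\ref{losev}. The subcategory
$\langle\Delta(\la)\mid\la\in\cF\rangle$ is stable under $\Theta_j^{\pm1}$, and the
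quotient functor identifies it with $\bD^b(\cP_{\cF})$, compatibly with $\Theta_j$.

Now put $z_i=a_i-en_i$. The condition $l(\la^i)\leq n_i$ says that the positions
$z_i-e,z_i-2e,\dots$ all carry beads. Clearly $s_j\Pi(a,\bn)=\Pi(s_ja,\bn)$. Let
$z\equiv j-1$ and $z'\equiv j$ be the two numbers $z_i$ that are moved by $s_j$. For
the ordered core $s_ja$ the pair $(z,z')$ is replaced by $(z'-1,z+1)$. So after
interchanging $a$ and $s_ja$, if necessary, we may assume that $z'\leq z+1$.

Suppose that $\cF$ meets $\Pi(a,\bn)$. For $x\equiv j$ and $x<z'$, both $x-1$ and $x$
then carry beads throughout $\cF$. So the only condition that varies within $\cF$,
apart from the number of ones, is that $t_r=0$ whenever $x_r\leq z$. Thus
$\cF\cap\Pi(a,\bn)$ consists of all sequences with a given number of ones that begin
with a given number of zeros. It follows that $\cF\cap\Pi(s_ja,\bn)$ consists of all
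sequences with a given number of ones that begin with a given number of ones.

The last set is an ideal of $\{0,1\}^m$. Hence its standard objects and its
costandard objects generate the same subcategory of $\bD^b(\cP_{\cF})$. By
Theorem~\ref{losev},
$$\Theta_j\langle\Delta(\la)\mid\la\in\cF\cap\Pi(a,\bn)\rangle
=\langle\Delta(\la)\mid\la\in\cF\cap\Pi(s_ja,\bn)\rangle .$$
This holds for all families, which proves the proposition.
\end{proof}

\subsection{Adding a runner.}

In this subsection and the next we pass from Theorem~\ref{ek} to Schur algebras.
Adding a full runner goes back to \cite{F}. Replacing one letter of a KLR algebra by
two is an idea of \cite{Mak} and \cite{RW}, and its relation to runners is studied
in \cite{Q}. The comparison of polynomial representations in Lemma~\ref{hecke}
follows the proof in \cite{R} of the isomorphism theorem of \cite{BK} and \cite{R}.

Fix $d$ and a large integer $K$. For $|\la|\leq d$, let $\la^+$ be the partition
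obtained by appending to the abacus of $\la$ a runner $e$ with beads in all rows
$r<K$. We take $K$ so large that all other beads lie in rows $r<K-1$. The partition
$\kappa=\varnothing^+$ is an $(e+1)$-core.

Let $0^+$ be the word with the two letters $0,e$, in this order. We call it a
{\em pair}. Put $i^+=i$ for $1\leq i\leq\ell$, and $\bi^+=i_1^+\cdots i_d^+$ for
$\bi\in I^d$. A word in $0,\dots,e$ is {\em balanced} if it has as many letters $0$
as letters $e$. It is {\em bad} if some prefix has more letters $e$ than letters $0$.
For $\bm=(m_0,\dots,m_\ell)$ put
$$\bg(\bm)=0^{(m_0)}1^{(m_1)}\cdots\ell^{(m_\ell)}e^{(m_0)} .$$
For a composition $\alpha$ of $d$, let $G_\alpha$ be the set of concatenations
$\bg(\bm_1)\bg(\bm_2)\cdots$ with $|\bm_s|=\alpha_s$.

\begin{lemma}\label{fock}
Let $\la$ run over the partitions of $d$.
\begin{itemize}
\item[(a)] $f_{\bi^+}\kappa=\sum_\la c_\la\la^+$, where $c_\la$ is the number of
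standard tableaux of shape $\la$ with sequence of letters $\bi$.
\item[(b)] If $\bj$ is bad, then no $\la^+$ occurs in $f_{\bj}\kappa$.
\item[(c)] The coefficient of $\la^+$ in $\sum_{\bg\in G_\alpha}f_{\bg}\kappa$ is
$K_{\la\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply $f_ef_0$ to some $\mu^+$. The first move takes a bead from runner $e$ to
runner $0$. The second move must fill the hole just created, because runner $\ell$
has no beads in the rows $r\geq K$. The net effect is a move with letter $0$ on the
abacus of $\mu$. This gives (a).

Suppose that $\kappa\subset\nu\subset\la^+$. The partitions $\kappa$ and $\la^+$
have the same first part, so $\nu$ has no beads in the rows $r\geq K$. Hence
$\nu/\kappa$ has at least as many letters $0$ as letters $e$, and in case of
equality $\nu=\mu^+$ for some $\mu$. This gives (b).

It also reduces (c) to finding the coefficient of $\la^+$ in $f_{\bg(\bm)}\mu^+$.
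On the abacus of $\mu$, the moves of $\bg(\bm)$ shift a set of distinct holes one
step back, $m_i$ of them from runner $i$. Every such shift that leaves the holes
distinct occurs exactly once. Holes correspond to columns, so this adds a horizontal
strip, and (c) follows.
\end{proof}

We will use the following observation twice.

\medskip\noindent
$(*)$ View a permutation $\pi$ as a diagram of strands. Let $U$ be an initial set of
strands at its source and $U'$ an initial set at its target. Then $\pi$ has a
reduced expression for which $\psi_\pi$ factors through a word having both
$U\cap U'$ and $U\cup U'$ as prefixes.

\medskip\noindent
To see this, arrange the strands in the groups $U\cap U'$, $U\setminus U'$,
$U'\setminus U$ and the rest, keeping the source order within each group. Any two
strands interchanged by this arrangement are also interchanged by $\pi$.

Let $\fb$ be the ideal of $R$ generated by the $1_{\bj}$ with $\bj$ bad, and put
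$\bar R=R/\fb$. Concatenation is defined in $\bar R$ for elements supported on
balanced words. Put
$$\omega_d=\sum_{\bi\in I^d}1_{\bi^+},\qquad \cA_d=\omega_d\bar R\omega_d .$$
The variables $y$ on the two strands of a pair are equal in $\cA_d$. Indeed, their
difference is $\pm\psi^2$, which factors through a bad word. Let $z_r\in\cA_d$ be
the variable on $i_r^+$. Let $\sigma_r\in\cA_d$ be the crossing of the subwords
$i_r^+$ and $i_{r+1}^+$, and let $\sigma_\pi$ be a reduced product of these for
$\pi\in S_d$.

\begin{lemma}\label{span}
The algebra $\cA_d$ is spanned by the elements $z^a\sigma_\pi1_{\bi^+}$. For
$\bg=\bg_1\bg_2\cdots\in G_\alpha$, the $\cA_d$-module $\omega_d\bar R1_{\bg}$ is
generated by the image of $\bigotimes_s\omega_{\alpha_s}\bar R1_{\bg_s}$.
\end{lemma}

\begin{proof}
Let $\bj=\bj_1\bj_2\cdots$ with all $\bj_s$ balanced, and let $\pi$ take $\bj$ to
$\bi^+$. For a set $U$ of strands, let $\delta(U)$ be the number of its letters $0$
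minus the number of its letters $e$. Let $U$ consist of the first few subwords
$\bj_s$, and let $U'$ consist of the first few subwords $i_t^+$. Then
$\delta(U\cap U')+\delta(U\cup U')=0$.

If $\delta(U\cap U')\neq0$ for some such $U$ and $U'$, then by $(*)$ we can choose
$\psi_\pi1_{\bj}$ to lie in $\fb$. Otherwise, by inclusion and exclusion, $\delta$
vanishes on the set of strands joining $\bj_s$ to $i_t^+$ for all $s,t$. So the two
strands of each pair in $\bi^+$ come from the same $\bj_s$. In that case $\pi$ is a
product of two permutations whose lengths add. The first rearranges each $\bj_s$
into a word of the form $\bi_s^+$, and the second permutes the subwords $i_t^+$.
Both assertions now follow from the basis theorem.
\end{proof}

Below, a hat denotes completion with respect to the grading. Thus polynomials in
the $z_r$ are replaced by power series. Put $[c]=1+q+\cdots+q^{c-1}$ for
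$c\in\Z/e\Z$. These are $e$ distinct elements of $k$. Define $x_r\in\cA_d$ by
$$x_r1_{\bi^+}=(q^{c}z_r+[c])1_{\bi^+},\qquad c=i_r-n .$$

\begin{lemma}\label{hecke}
There are homomorphisms $H_d\to\hat\cA_d$, compatible with concatenation, with the
following properties.
\begin{itemize}
\item[(a)] $qx_{r+1}=T_rx_rT_r+T_r$, and every finite-dimensional graded quotient of
$\cA_d$ is generated by $x_1$ and the $T_r$.
\item[(b)] The completion of $\bigoplus_{|\bm|=d}\omega_d\bar R1_{\bg(\bm)}$ is
generated over $\hat\cA_d$ by one vector on which all $T_r$ act by $q$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $\omega_d(\Pol/\fb\Pol)$ is
$\cV=\bigoplus_{\bi\in I^d}k[z_1,\dots,z_d]1_{\bi^+}$. It is a quotient of $\cV$ by
the remark before Lemma~\ref{span}. Fix $\bi$ and give each letter of $i_r^+$ the
value $z_r\in k(z_1,\dots,z_d)$. An element $g\in\Pol$ can be evaluated at any
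reordering $o$ of this list of letters with values. Call $o$ {\em good} if the letter
$0$ of each pair precedes the letter $e$ of that pair.

Equal letters have distinct values, so $(\psi_rg)(o)$ is a linear combination of
$g(o)$ and $g(\tau_ro)$. If $o$ is good and $\tau_ro$ is not, then the coefficient
of $g(\tau_ro)$ is a difference of two equal values, hence zero. So the elements
that vanish at all good $o$ form a submodule of $\Pol$. The word of a good
reordering is not bad, so this submodule contains $\fb\Pol$. This proves the
assertion about $\cV$.

Next we find the action of $\sigma_r$ on the component $\bi$ of $\cV$. Let $\tau_r$
act on $\cV$ by permuting both the $z$'s and the entries of $\bi$. Suppose that
$i_r\neq i_{r+1}$. The definition of $\psi_r$ shows that $\sigma_r$ acts as
$\pm(z_r-z_{r+1})\tau_r$ if $i_r=i_{r+1}+1$ in $I$, and as $\tau_r$ otherwise. This
includes the case $e=2$.

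If $i_r=i_{r+1}$, then $\sigma_r$ acts as $\pm(z_r-z_{r+1})^{-1}(1-\tau_r)$. Only the
case of two pairs needs proof. There are just two good reorderings of two pairs with
word $0,e,0,e$, so $\sigma_r=g+g'\tau_r$ for rational functions $g,g'$. The four
crossings contribute two denominators and one linear factor to $g'$, so
$g'=\pm(z_r-z_{r+1})^{-1}$. Since $\sigma_r$ lowers degrees, it kills constants, and
so $g=-g'$.

Thus $\sigma_\pi1_{\bi^+}$ acts as a non-zero multiple of $\pi$ plus multiples of
shorter permutations. By Lemma~\ref{span}, the algebra $\hat\cA_d$ acts faithfully on
$\hat\cV$.

The space $\hat\cV$ is the product of the completions of $k[x_1,\dots,x_d]$ at the
points $([c_1],\dots,[c_d])$. The Demazure--Lusztig operators
$$T_r=q-\frac{qx_r+1-x_{r+1}}{x_r-x_{r+1}}\,(1-\tau_r)$$
satisfy the relations of $H_d$ and the identity in (a). On the component $\bi$, the
numerator is a unit times $z_r-z_{r+1}$ if $i_{r+1}=i_r+1$, and is a unit otherwise.
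The denominator is a unit times $z_r-z_{r+1}$ if $i_{r+1}=i_r$, and is a unit
otherwise. Hence
$$1_{\bi^+}T_r=g1_{\bi^+}+g'1_{\bi^+}\sigma_r,$$
where $g$ and $g'$ are power series in $z_r,z_{r+1}$ that depend only on
$i_r,i_{r+1}$, and $g'$ is invertible. This defines the homomorphisms. In a
finite-dimensional graded quotient of $\cA_d$, the $z_r$ and the $1_{\bi^+}$ are
polynomials in $x_1,\dots,x_d$. So (a) holds.

By the basis theorem, each non-zero $1_{\bj}R1_{\bg(\bm)}$ is free of rank one over
$k[y]$. A generator is given by the shortest permutation that takes the underlying
word of $\bg(\bm)$ to $\bj$. The letters of $\bg(\bm)$ increase, so the natural map
$R1_{\bg(\bm)}\to\Pol$ sends this generator to $1_{\bj}$. Hence $R1_{\bg(\bm)}$ is
the part of $\Pol$ supported on the rearrangements of that word. The module in (b)
is therefore $\hat\cV$, and $\sum_{\bi}1_{\bi^+}$ is the required vector.
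\end{proof}

Since $\kappa$ is a core, there is a divided word $\bk$ with
$f_{\bk}\varnothing=\kappa$. Put
$$\eta=1_{\bk}\otimes\omega_d\in R^{\Lambda},\qquad
Q_\alpha=\bigoplus_{\bg\in G_\alpha}R^{\Lambda}(1_{\bk}\otimes1_{\bg}).$$

\begin{proposition}\label{young}
There is an isomorphism $\eta R^{\Lambda}\eta\cong H_d$ under which
$\eta Q_\alpha\cong M^{\alpha}$. The block of $H_d$ with core $\rho$ is the
truncation of the block of $R^{\Lambda}$ with core $\rho^+$ and the same weight.
\end{proposition}

\begin{proof}
The map $x\mapsto1_{\bk}\otimes x$ sends $R$ onto
$(1_{\bk}\otimes1)R^{\Lambda}(1_{\bk}\otimes1)$; compare \cite{Ev}. To prove this,
take a permutation that joins two words beginning with the content $\theta$ of
$\kappa$ and does not preserve the first $|\kappa|$ strands. By $(*)$ its diagram
can be chosen to factor through a word with prefixes of contents $\theta-\gamma$ and
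$\theta+\gamma$, where $\gamma>0$. By (\ref{dim}) the diagram is zero in
$R^{\Lambda}$ unless both are contents of partitions.

A partition of content $\beta$ has weight $(\Lambda,\beta)-(\beta,\beta)/2$. So the
two weights would have sum $-(\gamma,\gamma)\leq0$. Then $\gamma$ would be a positive
multiple of the null root, and $\theta-\gamma$ would have negative weight, which is
impossible. Since $1_{\bk}R^{\Lambda}1_{\bk}=k$ by (\ref{dim}), surjectivity follows
from the basis theorem.

By (\ref{dim}) and Lemma~\ref{fock}(a),(b), we have
$\eta R^{\Lambda}(1_{\bk}\otimes1_{\bj})=0$ for bad $\bj$. Hence
$\eta R^{\Lambda}\eta$ is a graded quotient of $\cA_d$, and $\eta Q_\alpha$ is a
quotient of $\bigoplus_{\bg\in G_\alpha}\omega_d\bar R1_{\bg}$.

For $d=1$, formula (\ref{dim}) shows that $1_{\bk}\otimes1_{i^+}$ is zero unless
$i\equiv n$, and that $\eta R^{\Lambda}\eta=k$. Hence $x_1=0$ in
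$\eta R^{\Lambda}\eta$ for every $d$. By Lemma~\ref{hecke}(a), the map
$H_d\to\eta R^{\Lambda}\eta$ is onto. Both algebras have dimension $d!$, by
(\ref{dim}) and Lemma~\ref{fock}(a), so it is an isomorphism. The $x_r$ correspond
to the Jucys--Murphy elements, whose multisets of eigenvalues separate the blocks of
$H_d$. This gives the statement on blocks.

By Lemmas~\ref{span} and \ref{hecke}(b), the module $\eta Q_\alpha$ is generated by a
vector on which the parabolic subalgebra of type $\alpha$ acts by $T_r\mapsto q$. So
it is a quotient of $M^{\alpha}$. The two modules have the same dimension, by
(\ref{dim}), Lemma~\ref{fock} and Young's rule.
\end{proof}

\subsection{Rouquier blocks.}

Let $a$ be a Rouquier core, and let $d$ be the degree of $\cP(a,w)$. For large $K$
the core $a^+$ is a Rouquier core for $e+1$ runners. We identify the modules over
the corresponding block of $R^{\Lambda}$ with $\cT'$-modules by Theorem~\ref{ek}.
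For a projective $\cT'$-module $Q$ put $\bar Q=\cT\otimes_{\cT'}Q$. Let $\ch_0Q$ be
obtained from $\ch Q$ by setting $X_e=0$, that is, by keeping only the partitions
$\la^+$.

The next step is the Morita equivalence predicted in \cite{KM2}, following
\cite{Tu}. We need it together with the labels of the Weyl modules.

\begin{proposition}\label{rock}
There is an equivalence between $\cP(a,w)$ and the category of $\cT$-modules under
which the multiplicity of $\Delta(\la)$ in $\bar Q$ is the coefficient of $\la^+$ in
$\ch Q$, for every projective $\cT'$-module $Q$.
\end{proposition}

\begin{proof}
{\em Step 1.} We have
\begin{equation}\label{dim0}
\dim\Hom_{\cT}(\bar Q,\bar Q')=(\ch_0Q,\ch_0Q').
\end{equation}
It is enough to check this for $Q=\cT'\xi_\mu$ and $Q'=\cT'\xi_\nu$. By (\ref{gg})
and the Cauchy identities, the right side is then the coefficient of $u^\mu v^\nu$ in
$$\prod_{s,t}\frac{\prod_{|i-j|=1}(1+u_{is}v_{jt})}
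{\prod_{i\leq\ell}(1-u_{is}v_{it})\prod_{i<\ell}(1-u_{is}v_{it})}.$$
By (\ref{gsl}) this coefficient is $\dim\xi_\mu\cT\xi_\nu$.

{\em Step 2.} Let $\xi_\circ$ be the sum of the $\xi_\mu$ with $\mu^\ell=0$, and let
$Q$ be the component of $R^{\Lambda}\eta$ in our block. We show that $Q$ and
$\cT'\xi_\circ$ have the same indecomposable summands.

Among the types of the summands of $Q$, take the one for which $(w_\ell,\dots,w_0)$
is lexicographically largest. Consider the part of $\ch Q$ that has degree $w_i$ in
$X_{i+1}$ for all $i$. By (\ref{gg}), only summands of the chosen type contribute to
it. The basis elements $\cT'\xi_\mu$ of this type contribute the linearly
independent functions $\prod\mathsf e_{\mu^i}(X_{i+1})$. So this part is non-zero.
By Lemma~\ref{fock}(a), $\ch Q$ does not involve $X_e$, and therefore $w_\ell=0$.

Thus every indecomposable summand of $Q$ is a summand of $\cT'\xi_\circ$. By
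Proposition~\ref{young}, the number of isomorphism classes of such summands is the
number of $\ell$-tuples of partitions of total size $w$. The same is true of
$\cT'\xi_\circ$, and the assertion follows.

{\em Step 3.} The idempotent $\xi_\circ$ annihilates the kernel of $\cT'\to\cT$. So
for all projective $Q,Q'$ we obtain maps
\begin{equation}\label{res}
\Hom_{\cT}(\bar Q,\bar Q')\to\Hom_{\xi_\circ\cT'\xi_\circ}(\xi_\circ Q,\xi_\circ Q')
\cong\Hom_{H_d}(\eta Q,\eta Q'),
\end{equation}
compatible with composition. To prove that they are injective, it suffices to find
for each $\mu$ an element $\zeta\in\xi_\circ\cT\xi_\mu$ that acts injectively on
$\xi_\mu\cT$.

Let $\mu'$ be $\mu$ with the colour $\ell$ deleted. Let $s_1,\dots,s_m$ be a list in
which each $s$ occurs $\mu^\ell_s$ times. Since $N\geq w$, there are distinct indices
$t_1,\dots,t_m$ with $\mu^{\ell-1}_{t_r}=0$. Put
$$\zeta=\xi_{\mu'}*(a_{\ell-1,\ell}E_{t_1s_1})*\cdots*(a_{\ell-1,\ell}E_{t_ms_m}).$$
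The space $\epsilon_\ell A$ has basis $\epsilon_\ell,a_{\ell,\ell-1}$, and left
multiplication by $a_{\ell-1,\ell}$ takes these to $a_{\ell-1,\ell},c_{\ell-1}$. Let
$b$ be a basis monomial of $\xi_\mu\cT$. Then $\zeta b$ is a sum of distinct basis
monomials with coefficients $\pm1$. There is one for each way of distributing the
factors of $b$ in the row $s$ of colour $\ell$ among the rows $t_r$ with $s_r=s$.
Each of these monomials determines $b$. So $\zeta$ acts injectively.

{\em Step 4.} Replace $Q_\alpha$, $M^{\alpha}$ and $P^{\alpha}$ by their components
in our blocks. By Lemma~\ref{fock}(c), $\ch_0Q_\alpha=\sum K_{\la\alpha}\la^+$, where
$\la$ runs over the block. Take $Q=Q_\alpha$ and $Q'=Q_\beta$ in (\ref{res}). By
(\ref{dim0}) and Proposition~\ref{young}, both sides have dimension
$\sum K_{\la\alpha}K_{\la\beta}$. Hence
$$\End_{\cT}\Bigl(\bigoplus\bar Q_\alpha\Bigr)\cong
\End_{H_d}\Bigl(\bigoplus M^{\alpha}\Bigr).$$
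The $\ch_0Q_\alpha$ span a space whose dimension is the number of partitions in the
block, and this number is the rank of $K_0(\cT')$. So the $Q_\alpha$ span
$K_0(\cT')\otimes\mathbb Q$, and $\bigoplus\bar Q_\alpha$ is a projective generator.
The resulting equivalence takes $\bar Q_\alpha$ to $P^{\alpha}$. The statement on
multiplicities holds for the $Q_\alpha$, and hence for all $Q$ by linearity.
\end{proof}

From now on we identify the two categories. For a family $\mu$, or a partition
$\mu$ in the block, put $\hgt\mu=\sum_i(\ell-i)|\mu^i|$. By (\ref{gg}), all Weyl
factors $\Delta(\la)$ of $\cT\xi_\mu$ satisfy $\hgt\la\leq\hgt\mu$. If
$\hgt\la=\hgt\mu$, then the multiplicity of $\Delta(\la)$ is
$\prod_iK_{\la^i\mu^i}$. In particular, the $\cT\xi_\mu$ with $\hgt\mu<h$ span the
same subspace of the Grothendieck group as the $\Delta(\la)$ with $\hgt\la<h$.
This has the following consequence.

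\medskip\noindent
$(**)$ The indecomposable summands of the $\cT\xi_\mu$ with $\hgt\mu<h$ are exactly
the projective covers of the $L(\la)$ with $\hgt\la<h$. All their Weyl factors have
height less than $h$.

\subsection{A generator and its endomorphisms.}

Let $a$ still be a Rouquier core. Let $\bn$ be any tuple with sum at most $N$, and
define $\fp$, $\fn$ and $\fe$ using diagonal blocks of sizes $n_0,\dots,n_\ell$. Let
$W_j\subset\Z^N$ be the span of the first $n_0+\cdots+n_j$ basis vectors, with
$W_{-1}=0$, and let $u_j$ be the coordinate projection onto $W_j$. Over $\Z$ we have
$$\fp=\{g\in\End W_\ell\mid gW_j\subset W_j\text{ for all }j\},$$
$$\fn=\{g\in\End W_\ell\mid gW_j\subset W_{j-1}\text{ for all }j\}.$$
In $M_N(A)$ put
$$u=\sum_{j=0}^{\ell}u_j\epsilon_j,\qquad D=\sum_{j=1}^{\ell}u_{j-1}a_{j,j-1}.$$
Then $u$ is an idempotent, and $D=uDu$ is odd with $D^2=0$. Hence
$\xi=u^{\otimes w}$ is an idempotent of $\cT$, and $D_w=D*u^{(w-1)}\in\xi\cT\xi$
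satisfies $D_w^2=0$.

Let $X^{\bullet}$ be the module $\cT\xi$, with its summand $\cT\xi_\nu$ placed in
degree $\hgt\nu$ and with the differential given by right multiplication by $D_w$.
This is a bounded complex of projective $\cT$-modules.

\begin{proposition}\label{gen}
The complex $X^{\bullet}$ generates $\cC(a,\bn)$, and $\RHom(X^{\bullet},-)$ induces
an equivalence $\cC(a,\bn)\simeq\per\Gamma^w(\fe)$.
\end{proposition}

\begin{proof}
We work over $\Z$ and then extend scalars. All differentials below are derivations
of the shuffle product. They involve two kinds of Koszul complexes, in which $x$ is
even and $\theta$ is odd:
\begin{equation}\label{kos}
\Gamma(x)\otimes\Lambda(\theta),\quad x^{(m)}\mapsto x^{(m-1)}\theta;
\qquad\qquad
S(x)\otimes\Lambda(\theta),\quad x^m\theta\mapsto x^{m+1}.
\end{equation}
Both are homotopy equivalent to $\Z\cdot1$.

{\em Step 1.} Put $\mathfrak A=uM_N(A)u$. Give $\epsilon_i\mathfrak A\epsilon_j$ the
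degree $i-j$, and take the supercommutator with $D$ as differential. Then
$\mathfrak A$ is the direct sum of two complexes
$$u\fa u\to\mathfrak A^1\qquad\text{and}\qquad\mathfrak A^{-1}\to u\fc u .$$
Up to sign, the first map is
$$\bigoplus_{j\geq0}\End W_j\to\bigoplus_{j\geq1}\Hom(W_{j-1},W_j),\qquad
(g_j)\mapsto(g_j|_{W_{j-1}}-g_{j-1}).$$
Since $c_\ell=0$, the second map is
$$\bigoplus_{j\geq1}\Hom(W_j,W_{j-1})\to\bigoplus_{j<\ell}\End W_j,\qquad
(h_j)\mapsto(h_{j+1}|_{W_j}+h_j),$$
where $h_0=0$. Both maps are onto, as one sees by choosing the components in order
of increasing $j$. Their kernels consist, respectively, of the elements
$$\sum_jgu_j\epsilon_j\quad(g\in\fp),\qquad\qquad
\sum_j(-1)^jhu_ja_{j-1,j}\quad(h\in\fn).$$
These elements span a subalgebra of $\mathfrak A$ isomorphic to $\fe$.

With endomorphisms written on the right, the dg endomorphism algebra of
$X^{\bullet}$ is $\xi\cT\xi$. Its differential is the supercommutator with $D_w$,
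which is the derivation induced by the differential of $\mathfrak A$. Since
$\fp\subset u\fa u$, the algebra $\Gamma^w(\fe)$ is a dg subalgebra of $\xi\cT\xi$
with zero differential.

Choose complements of $\fp$ in $u\fa u$ and of $\fn$ in $\mathfrak A^{-1}$. By
(\ref{gsl}), the complex $\xi\cT\xi$ is the part of degree $w$ in the tensor product
of $\Gamma(\fp)\otimes\Lambda(\fn)$ with complexes (\ref{kos}). The first complement
gives complexes of the first kind, and the second gives complexes of the second
kind. So $\Gamma^w(\fe)\to\xi\cT\xi$ is a quasi-isomorphism in every characteristic.
By \cite{Ke}, the functor $\RHom(X^{\bullet},-)$ induces an equivalence
$\langle X^{\bullet}\rangle\simeq\per\Gamma^w(\fe)$.

{\em Step 2.} Decompose $M_N(A)u$ into its columns. A column whose index belongs to
$W_i$ but not to $W_{i-1}$ is a sum of $N$ copies of the complex
$$A\epsilon_\ell\to A\epsilon_{\ell-1}\to\cdots\to A\epsilon_i .$$
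For $i<j\leq\ell$ its differential sends $\epsilon_j$ to $a_{j,j-1}$ and $a_{j-1,j}$
to $c_{j-1}$. The only remaining basis elements are $\epsilon_i$ and, if $i>0$, the
arrow $a_{i-1,i}$. They lie in the last term.

The differential of $X^{\bullet}$ preserves the number of factors that a monomial
has in each column. So $X^{\bullet}=\bigoplus_\mu X^{\bullet}_\mu$, where
$\mu=(\mu^0,\dots,\mu^\ell)$ has sum $w$ and $\mu^i$ is supported on the $n_i$
indices that belong to $W_i$ but not to $W_{i-1}$. The last term of
$X^{\bullet}_\mu$ is $\cT\xi_\mu$. The other terms are sums of modules $\cT\xi_\nu$
with $\hgt\nu<\hgt\mu$.

By (\ref{kos}) again, $X^{\bullet}_\mu$ has cohomology only in its last degree. This
cohomology $M_\mu$ is spanned by monomials in the $\epsilon_iE_{st}$ and the
$a_{i-1,i}E_{st}$. Therefore $\xi_\nu M_\mu=0$ whenever $\hgt\nu<\hgt\mu$. It follows
that $M_\mu$ is the largest quotient of $\cT\xi_\mu$ annihilated by all these
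$\xi_\nu$.

By $(**)$, this quotient is obtained by removing from $\cT\xi_\mu$ the Weyl factors
of height less than $\hgt\mu$. So $M_\mu$ has a filtration in which $\Delta(\la)$
occurs $\prod_iK_{\la^i\mu^i}$ times. Only partitions $\la\in\Pi(a,\bn)$ can occur.
Since the Kostka matrices are unitriangular, induction on the dominance order shows
that every $\Delta(\la)$ with $\la\in\Pi(a,\bn)$ lies in
$\langle X^{\bullet}\rangle$. Thus $\langle X^{\bullet}\rangle=\cC(a,\bn)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}.}

(i) List the runners of $\rho$ in the chosen order. Let $a$ be the resulting ordered
core and $\bn$ the corresponding list of the numbers $n_i$. A partition has at most
$n$ parts if and only if all negative positions carry beads. So (\ref{embed})
identifies $\bD^b(B(n,\rho,w))$ with $\cC(a,\bn)$.

Some product of the $s_j$ takes $a$ to a Rouquier core $a'$. By
Proposition~\ref{reflect}, a corresponding product $\Phi$ of functors
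$\Theta_j^{\pm1}$ takes $\cC(a,\bn)$ onto $\cC(a',\bn)$. Proposition~\ref{gen} now
gives the required equivalence $\Psi$.

(ii) Let $q=1$, so that $e=p$. Let $Y\in\cP(\rho,w)$, and let $Y_n$ be its truncation
to $S(n,d)$. The cone of the counit of the adjunction in (\ref{embed}) is right
orthogonal to $\cC(a,\bn)$. Hence
$$\Psi(Y_n)\cong\RHom(X^{\bullet},\Phi Y).$$
We apply this to $Y=L(\rho)\otimes M^{(1)}$, where $M\in\cP_w$. Truncation commutes
with tensor products and with the Frobenius twist.

View the objects of $\cP_d$ as polynomial functors of a vector space $V$. The sum of
the $F_j$ is the tensor product with $V$. The sum of the $E_j$ takes the part of the
value on $V\oplus k$ that has degree one in the last coordinate. Both operations
commute with $-\otimes M^{(1)}$. By Steinberg's tensor product theorem,
$-\otimes M^{(1)}$ preserves cores. Hence it commutes with each $E_j$ and $F_j$.

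Since $\rho$ is a core, $L(\rho)$ is annihilated by $E_j$ or by $F_j$. So exactly one
term of $\Theta_j^{\pm1}$ is non-zero on $L(\rho)$, and its value is $L(s_j\rho)$.
Consequently $\Phi Y\cong L(\rho')\otimes M^{(1)}$, up to a shift independent of
$M$, where $\rho'$ is the core underlying $a'$. We absorb this shift in $\Phi$.

The composition factors of $L(\rho')\otimes M^{(1)}$ have the form
$L(\rho')\otimes L(\nu)^{(1)}=L(\la)$ with $\la=\rho'+p\nu$. Here $\la^\ell=\nu$ and
$\hgt\la=0$. By $(**)$, $L(\la)$ has type $(0,\dots,0,w)$. So the action of $\cT$ on
$L(\rho')\otimes M^{(1)}$ reduces to that of its idempotent truncation to the colour
$\ell$. This truncation is $S(N,w)$, because $\epsilon_\ell A\epsilon_\ell$ has rank
one. We obtain an exact functor $\varphi:\cP_w\to\cP_w$. It is fully faithful, since
$L(\rho')$ remains simple over the first Frobenius kernel.

For $\mu$ of type $(0,\dots,0,w)$, the multiplicity of $\Delta(\la)$ in $\cT\xi_\mu$
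is $K_{\nu\mu^\ell}$. So the projective cover of $L(\la)$ is a summand of
$\cT\xi_\mu$ when $\mu^\ell=\nu$, and is a summand only when $\nu$ dominates
$\mu^\ell$. This means that $\varphi L(\nu)\cong L(\nu)$.

It follows that $\varphi\Delta(\nu)$ has simple head $L(\nu)$ and the same
composition factors as $\Delta(\nu)$. Hence $\varphi\Delta(\nu)\cong\Delta(\nu)$, and
dually $\varphi\nabla(\nu)\cong\nabla(\nu)$.

Finally, $\RHom(X^{\bullet},\varphi M)=\xi\,\varphi M=u_\ell^{\otimes w}\varphi M$ is
the truncation of $\varphi M$ to $S(n,w)$, placed in degree $0$. By Step~1 of the
proof of Proposition~\ref{gen}, the algebra $\Gamma^w(\fe)$ acts on it through
$\Gamma^w(\fp)\subset S(n,w)$. Theorem~\ref{main} is proved. \qed

\medskip
Corollary~\ref{cor} follows. The algebra $\fe$ does not involve $q$ or the zero
entries of $\bn$, and the order of the entries is arbitrary. Replacing each $n_i$ by
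$\min(n_i,w)$ does not change $\cC(a',\bn)$, so by Proposition~\ref{gen} it does not
change $\per\Gamma^w(\fe)$.

\section{Cohomology of the first Frobenius kernel}

In this section $q=1$ and $p>0$. We refer to \cite{J2} for the standard facts on
rational modules. In particular, Ext groups between polynomial $GL(m)$-modules may
be computed over the Schur algebra. Equivalently,
\begin{equation}\label{don}
\Ext^{\bullet}_{GL(m)}\bigl(M,\;k[GL(m)]/k[M_m]\bigr)=0
\quad\text{for every polynomial module }M .
\end{equation}

\subsection{Extensions over $\Gamma^w(\fe)$.}

\begin{lemma}\label{ext}
Let $M$ and $M'$ be finite-dimensional $\Gamma^w(\fp)$-modules. In the derived
category of the dg algebra $\Gamma^w(\fe)$ we have
$$\Hom(M,M'[i])\cong\bigoplus_j\Ext_P^{i-2j}(M,M'\otimes S^j\fn^*).$$
\end{lemma}

\begin{proof}
The graded bialgebra $\cO(\fe)=S(\fp^*)\otimes\Lambda(\fn^*)$ is dual to
$\bigoplus_w\Gamma^w(\fe)$. Inverting the determinant gives the coordinate ring of
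the graded supergroup $\tilde P=P\ltimes\fn[1]$ of units of $\fe$. Its modules are
the graded $P$-modules with a compatible action of $\Lambda(\fn)$. Call such a module
{\em polynomial} if it is an $\cO(\fe)$-comodule. Let $\tilde P$ act on $\cO(\fe)$ by
right translation. We claim that
\begin{equation}\label{acyc}
\Ext^{>0}_{\tilde P}(M,\cO(\fe))=0
\quad\text{for every finite-dimensional polynomial }M .
\end{equation}

We use induction on the number of non-zero diagonal blocks. Let the first one have
size $m$. Let $\fe'$ and $\tilde P'$ be obtained by deleting the first block row and
the first block column. Then $\tilde P=\tilde P'\ltimes J$, where $J$ consists of
the elements that agree with the identity outside the first block row. Further,
$J=GL(m)\ltimes U$, where $U$ is a vector supergroup. Under conjugation by $GL(m)$
it is a sum of copies of the natural module.

We have $\cO(\fe)=\cO_1\otimes\cO(\fe')$, where $\cO_1$ is the ring of polynomial
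functions of the first block row, and $J$ acts trivially on $\cO(\fe')$. As a
$GL(m)$-module, $C=k[J]/\cO_1$ is a direct sum of copies of $k[GL(m)]/k[M_m]$. The
Hochschild complex of $U$ gives a spectral sequence
$$\Ext^b_{GL(m)}(M,\,C\otimes k[U]^{\otimes r})\ \Longrightarrow\
\Ext^{b+r}_J(M,C).$$
The module $k[U]^{\otimes r}$ is a direct sum of duals of finite-dimensional
polynomial $GL(m)$-modules. So the left side vanishes by (\ref{don}). Since $k[J]$ is
an injective $J$-module, we get $\Ext^{>0}_J(M,\cO_1)=0$. We also get that evaluation
at the identity is an isomorphism $\Hom_J(M,\cO_1)\cong M^*$.

This isomorphism is $\tilde P'$-equivariant, because $\tilde P'$ fixes the first
block row of the identity. The Hochschild--Serre spectral sequence now gives
$\Ext^{\bullet}_{\tilde P}(M,\cO(\fe))\cong\Ext^{\bullet}_{\tilde P'}(M,\cO(\fe'))$,
and (\ref{acyc}) follows by induction.

By (\ref{acyc}), an injective resolution in the category of graded
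$\Gamma^w(\fe)$-modules also computes Ext groups over $\tilde P$. The modules $M$ and
$M'$ lie in degree $0$, and $\fn[1]$ acts trivially on them. The group
$\Ext^j_{\Lambda(\fn)}(k,k)=S^j\fn^*$ lies in internal degree $j$. So the part of
internal degree $j$ in $\Ext^b_{\tilde P}(M,M')$ is
$\Ext_P^{b-j}(M,M'\otimes S^j\fn^*)$. As $\Gamma^w(\fe)$ has zero differential,
$\Hom(M,M'[i])$ is the sum of these parts over $b+j=i$.
\end{proof}

\subsection{Proof of Theorem~\ref{frob}.}

Let $\fg$ be the Lie algebra of $G$, and put $L=L(\rho)=\nabla(\rho)$. The set
$G\cdot\fn\subset\fg$ is the closure of the nilpotent orbit whose Jordan type is
conjugate to the partition formed by the $n_i$. We use three known results, each
valid for $GL(n)$ in all characteristics.
\begin{itemize}
\item[a)] $R^b{\rm Ind}_P^G\,S^j\fn^*=0$ for $b>0$, and
${\rm Ind}_P^G\,S^j\fn^*=k[G\cdot\fn]_j$ \cite{MK}.
\item[b)] The $G$-module $k[G\cdot\fn]_j$ has a good filtration \cite{D1}.
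\item[c)] There is a natural homomorphism of graded $G$-algebras
$$\chi:S^{\bullet}(\fg^*)^{(1)}\to\Ext^{2\bullet}_{G_1}(L,L),$$
and the zero set of its kernel is the support variety of $L$ \cite{FP2}. This
variety is $G\cdot\fn$ \cite{J1}, \cite{NPV}.
\end{itemize}

Put $H^i=\Ext^i_{G_1}(L,L)^{(-1)}$. The centre of $G$ acts trivially on $H^i$ and on
$k[G\cdot\fn]$. So it suffices to test these modules against the Weyl modules
$\Delta(\mu)$, where $\mu\in\Z^n$ is dominant with sum $0$.

For large $s$, the modules $M=\Delta(\mu)\otimes\det^s$ and $M'=\det^s$ are a Weyl
module and a dual Weyl module of $S(n,ns)$. Applying Theorem~\ref{main} with $w=ns$,
then Lemma~\ref{ext}, and then a), we obtain
\begin{align*}
\Ext^i_G(L\otimes\Delta(\mu)^{(1)},L)
&\cong\Ext^i_G(L\otimes M^{(1)},L\otimes M'^{(1)})\\
&\cong\bigoplus_j\Ext_P^{i-2j}(\Delta(\mu),S^j\fn^*)\\
&\cong\bigoplus_j\Ext_G^{i-2j}(\Delta(\mu),k[G\cdot\fn]_j).
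\end{align*}
By b), this is zero for odd $i$, and equals $\Hom_G(\Delta(\mu),k[G\cdot\fn]_j)$ for
$i=2j$.

Now consider the spectral sequence
$$E_2^{b,i}=\Ext^b_G(\Delta(\mu),H^i)\ \Longrightarrow\
\Ext^{b+i}_G(L\otimes\Delta(\mu)^{(1)},L).$$
We prove by induction on $i$ that $H^i$ has a good filtration. If this holds in all
degrees $i'<i$, then $E_2^{b,i'}=0$ for $b>0$ and $i'<i$. So $E_2^{0,i}$ is the
abutment in degree $i$, and $E_2^{1,i}$ is a subquotient of the abutment in degree
$i+1$.

If $i$ is odd, we get $\Hom_G(\Delta(\mu),H^i)=0$ for all $\mu$, and so $H^i=0$. If
$i=2j$, we get $\Ext^1_G(\Delta(\mu),H^i)=0$ for all $\mu$, and so $H^i$ has a good
filtration. The multiplicity of $\nabla(\mu)$ in it is $\dim E_2^{0,i}$, which is
also its multiplicity in $k[G\cdot\fn]_j$. Therefore
$$\dim H^{2j}=\dim k[G\cdot\fn]_j .$$

By c), the kernel of $\chi$ is contained in the ideal of $G\cdot\fn$. So the image
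of $S^j(\fg^*)^{(1)}$ under $\chi$ has dimension at least $\dim k[G\cdot\fn]_j$. By
the last equality, $\chi$ is onto and its kernel is exactly this ideal. This
proves (ii).

For $\rho=\varnothing$ write $n=ps+r$ with $0\leq r<p$. Then $r$ of the numbers $n_i$
equal $s+1$, and the others equal $s$. So $G\cdot\fn$ is the closure of the orbit of
Jordan type $(p^s,r)$, which is $\mathcal N_p$. This proves (i). \qed

\end{document}
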